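\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\operatorname{HF}}\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sp}{\operatorname{Sp}}\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title[Contact invariance of the spectrum]{Torsion in equivariant Floer cohomology\\ and contact invariance of the spectrum of surface singularities}
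\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge spectrum of an isolated surface singularity in $\C^3$ is determined by its link, viewed as a contact submanifold of the sphere. In any dimension, the contact link determines the sum of the spectral numbers lying over each eigenvalue of the monodromy. We read these sums from the orders of torsion groups in the equivariant Floer cohomology of the iterates of the monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon(\C^n,0)\to(\C,0)$, $n\geq 3$, be a holomorphic germ with an isolated critical point. Write $H_\lambda$ for the generalized $\lambda$-eigenspace of the monodromy on the middle cohomology of the Milnor fiber, and $F^\bullet$ for the Hodge filtration \cite{Steenbrink}. The \emph{spectrum} $\Sp(f)$ is the multiset in which $\alpha\in\Q$ has multiplicity
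\[
\dim\Gr_F^{\lfloor n-\alpha\rfloor}H_{\exp(-2\pi i\alpha)} .
\]
It lies in $(0,n)$ and is symmetric about $n/2$. The \emph{link} $L_f$ is the intersection of $f^{-1}(0)$ with a small sphere $\mathbb S$. It is a contact submanifold, and the pair $(\mathbb S,L_f)$ does not depend on the radius or on the coordinates \cite{Varchenko}. Two germs $f,g$ have \emph{embedded contactomorphic links} if some contactomorphism of $\mathbb S$ takes $L_f$ to $L_g$.

\begin{theo}\label{theo:surfaces}
Let $f,g\colon(\C^3,0)\to(\C,0)$ have isolated critical points and embedded contactomorphic links. Then $\Sp(f)=\Sp(g)$.
\end{theo}

We deduce this from a statement valid in every dimension. For $\lambda\in\C^*$, let $\sigma_\lambda(f)$ be the sum, with multiplicities, of those $\alpha\in\Sp(f)$ for which $\exp(-2\pi i\alpha)=\lambda$.

\begin{theo}\label{theo:sums}
Let $f,g\colon(\C^n,0)\to(\C,0)$ have isolated critical points and embedded contactomorphic links. Then $\sigma_\lambda(f)=\sigma_\lambda(g)$ for every $\lambda$.
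\end{theo}

Theorem \ref{theo:surfaces} settles the surface case of Question \ref{q} below. For $n\geq4$ we do not obtain the whole spectrum, except in special cases, see Corollary \ref{cor:rational} and Remark \ref{rem:limit}.

\subsection{Summary of the method}

Floer cohomology carries no known Hodge filtration, so we look for a more elementary quantity which is visible on both sides. Let $\sum N_iE_i$ be the divisor of $f$ on a log resolution, and let $E_{ij}^\circ$ be the open part of $E_i\cap E_j$. A Riemann--Roch computation shows that $\sigma_\lambda(f)$ depends only on $\dim H_\lambda$, on the multiplicities $N_i$, and on the Euler characteristics $\chi(E_{ij}^\circ)$.

The same strata appear in the dynamics of the monodromy $\phi$. For a large prime $p$, each positive solution of $aN_i+bN_j=p$ gives a circle bundle over $E_{ij}^\circ$ consisting of $p$-periodic points. Such a bundle contributes nothing to the Lefschetz number. However, $\Z/p$ rotates its circles freely, and the equivariant cohomology of such a circle with coefficients in $\Z_p[\zeta_p]$ is a single copy of $\F_p$. Thus the alternating product of the \emph{orders} of the equivariant Floer groups counts these solutions, with weights $\chi(E_{ij}^\circ)$. The proof has three steps.
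\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=*]
\item We show that the equivariant Floer cohomology of each iterate of $\phi$ depends only on the embedded contact link.
\item To reach the strata with $\gcd(N_i,N_j)>1$ we need all the iterates $\phi^{pl}$. The fixed points of $\phi^l$ then produce torsion in infinitely many degrees. We remove it using the localization theorem of Seidel and Shelukhin--Zhao, and we compute the resulting integer $\tau_{p,l,h}$.
\item We let $p$ vary. The part of $\tau_{p,l,h}$ which is periodic in $p$ determines $\sigma_\lambda(f)$. Here we use the nonvanishing of Dirichlet $L$-functions at $1$.
\end{enumerate}

\subsection{Outline}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:local} we reduce Floer cohomology in a short action window to Morse theory. Steps 1 and 2 occupy Sections \ref{sec:contact} and \ref{sec:torsion}. Section \ref{sec:Hodge} contains the Hodge-theoretic computation, and Step 3 is carried out in Section \ref{sec:proof}.

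\subsection{A brief history of the problem}

The spectral numbers are distinguished logarithms of the eigenvalues of the monodromy, and it is an old problem to find out how much geometry is needed to single them out; see \cite{vanStraten} for an introduction to the subject. N\'emethi \cite{Nemethi} proved that the real Seifert form is equivalent to the spectral pairs modulo $2$. For plane curves, this gives the whole spectrum. For surfaces, it does not distinguish $\alpha\in(0,1)$ from $\alpha+2$. The question whether topology determines even the log canonical threshold $\min(\{1\}\cup\Sp(f))$ is recorded in \cite[\S1.6]{Budur}. For the multiplicity, counterexamples to topological invariance have recently been announced \cite{OpenAI}.

The closest earlier result is due to McLean \cite[Theorem 1.1]{McLean}. He proved that the multiplicity and the log canonical threshold are invariants of the embedded \emph{contact} link. This leads to the following.

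\begin{question}\label{q}
Does the embedded contact link of an isolated hypersurface singularity determine its spectrum?
\end{question}

The expectation that the spectrum has a symplectic meaning is not ours; to our knowledge it is due to Arnol'd and van Straten. For quasihomogeneous polynomials, Klein \cite{Klein} related the spectrum to a spectral flow attached to the symplectic monodromy. McLean's argument uses the extreme nonzero degree of Floer cohomology, and it recovers at most the smallest spectral number. For surfaces, Theorem \ref{theo:surfaces} recovers all of them, with multiplicities. In particular, the jumping numbers of the multiplier ideals of $f$ \cite{Budur-spectrum} and the spectral genus \cite{EF} are contact invariants when $n=3$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Resolutions}

A \emph{resolution} of $f$ is a sequence of blowups over the origin after which the divisor $\sum_iN_iE_i$ of $f$ has simple normal crossings. We denote by $E_0$ the proper transform of $f^{-1}(0)$, so $N_0=1$, and by $\nu_i-1$ the discrepancy of $E_i$. Put $E_J^\circ=\bigcap_{i\in J}E_i\setminus\bigcup_{i\notin J}E_i$. The function $f$ determines a cyclic covering $\widetilde E_J^\circ\to E_J^\circ$ of degree $\gcd(N_i:i\in J)$, see \cite{DL}. The resolution is \emph{$m$-separating} if $N_i+N_j>m$ whenever $i\ne j$ and $E_i\cap E_j\neq\emptyset$. This can be arranged by blowing up double intersections \cite[Lemma 2.4]{McLean}.

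We put $\saw{x}=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for $x\in\Z$. This is an odd function on $\R/\Z$.

\subsection{Open books}\label{sec:books}

The Hamiltonian vector field of $K$ is defined by $\omega(\cdot,X_K)=dK$, and its flow is denoted by $\psi_t^K$. An \emph{open book} $(M,\lambda_M,\phi)$ consists of a Liouville domain with connected boundary $L$, and an exact symplectomorphism $\phi$ equal to the identity near $L$. We extend $\phi$ to the completion $\widehat M$. Each contact form $\beta$ on $L$ gives a \emph{radial coordinate} $r$ near infinity, defined by $\lambda_M=r\beta$.

Let $T=\R\times\widehat M/\big((t+1,x)\sim(t,\phi(x))\big)$, with its projection $\theta\colon T\to\R/\Z$. For $\kappa\gg0$ there is a contact form $\alpha$ on $T$ such that $d\alpha$ is induced by $d\lambda_M$, and $\alpha=\kappa\,d\theta+r\beta$ outside a compact set. In the coordinate $w=\sqrt{\kappa/r}\,e^{2\pi i\theta}$, the form $\alpha/r=\beta+|w|^2d\theta$ extends across $L=\{w=0\}$. The closed contact manifold $T\cup L$, together with $L$, is the \emph{contact pair} of the open book \cite{Giroux}. By Gray stability, it is unchanged by an isotopy of open books.

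We use the following symplectic version of A'Campo's model \cite{ACampo} of the monodromy.

\begin{prop}[{\cite[\S7.2, Proposition 7.4 and its proof]{FP}}]\label{prop:model}
Fix an $m$-separating resolution of $f$. The symplectic monodromy of the Milnor fibration in the tube is isotopic to an open book $(M,\lambda_M,\phi)$ containing disjoint compact codimension zero submanifolds with corners $B_i$, for $N_i\mid m$, with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For every $k\mid m$ we have $\Fix\phi^k=\bigsqcup_{N_i\mid k}B_i$.
\item Near $B_i$ we have $\phi=\delta_i\circ\psi_1^{K_i}$. Here $\delta_i$ generates a free symplectic action of $\Z/N_i$, and $K_i\leq0$ is a $\delta_i$-invariant function whose zero set and critical set both equal $B_i$.
\item For $i\neq0$, the interior of $B_i$ is $\widetilde E_i^\circ$, and $\delta_i$ generates its deck group. The set $B_0$ is a neighborhood of $\partial M$.
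\item The Conley--Zehnder index of $B_i\subseteq\Fix\phi^k$ is $2k(\nu_i/N_i-1)$.
\end{enumerate}
\end{prop}

In the notation of \cite{FP}, the map $\delta_i$ translates the angular coordinate $\theta_i$ by $1/N_i$, and $K_i=-\varepsilon_0(\bar v_i+1)/N_i$. The minus sign reflects the opposite convention for $X_K$ used there. We call this open book an \emph{A'Campo model} of $f$. The next fact is well known.

\begin{lema}\label{lem:pair}
The contact pair of an A'Campo model of $f$ is contactomorphic to $(\mathbb S,L_f)$.
\end{lema}
\begin{proof}
We may replace the model by the monodromy of the tube, and assume that $f$ is a polynomial. Fix Milnor radii $\varepsilon'<\varepsilon$. Let $\chi\geq0$ be a convex function of $|z|^2$ which vanishes exactly for $|z|\leq\varepsilon'$ and equals $1$ for $|z|=\varepsilon$. For $a>0$ and $b,c\geq0$, the function $a|z|^2+b\chi+c|f|^2$ is strictly plurisubharmonic. By \cite[Corollary 3.4]{Milnor} it has no critical points in the punctured ball, and the same holds for its restriction to $f^{-1}(0)$. By Gray stability, each of its closed level hypersurfaces in the ball, paired with its intersection with $f^{-1}(0)$, is contactomorphic to $(\mathbb S,L_f)$.

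Take $b=1$, $c=\delta^{-2}$ and the level $1$, where $a\ll\delta\ll\varepsilon'$. This hypersurface is $C^\infty$-close to the tube $\{|f|=\delta,\ |z|\leq\varepsilon'\}$ with a cap $L\times\mathbb D$ attached along the collar. Its contact form is proportional to $\lambda_{\rm std}+A\,d\theta$, where $2\pi\theta=\arg f$ and $A$ is a constant multiple of $|f|^2\delta^{-2}/(a+\chi')$. The form $\lambda_{\rm std}$ is fiberwise Liouville, and on the cap it is $C^1$-close to the pullback of its restriction to $f^{-1}(0)$. The function $A$ is large on the tube and decreases to zero along the cap. These properties imply the contact condition. The form defining the contact pair has the same description, with the same fiberwise symplectic structure. Hence linear interpolation and Gray stability finish the proof.
\end{proof}

\subsection{Equivariant Floer cohomology}\label{sec:Floer}

Let $(M,\lambda_M,\phi)$ be an A'Campo model. We use the grading which is trivial near $\partial M$; it is the one in Proposition \ref{prop:model}(d). Choose a radial coordinate and a function $k(r)$ which vanishes for $r\leq r_0$, has small positive derivative for $r>r_0$, and is linear at infinity. Here ``small'' means that $mk'$ is less than every Reeb period. We compose $\phi$ with $\psi_1^k$ and keep the letter $\phi$ for the result. This only lengthens the collar of $B_0$, and replaces $K_0$ by $K_0+k$.

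The Floer cohomology of $\phi^m$ is built on the space
\[
\mathcal L_m=\{\gamma\colon\R\to\widehat M\ :\ \phi^m(\gamma(t+m))=\gamma(t)\}.
\]
The map $(\rho\gamma)(t)=\phi(\gamma(t+1))$ generates an action of $\Z/m$ on $\mathcal L_m$ which preserves the action functional. We divide this functional by $m$, so that iteration does not change the action. Our conventions are cohomological: the Floer complex of a small Morse function is its Morse cochain complex, graded by the index.

Fix $h\mid m$ and let $G=\langle\rho^h\rangle\subseteq\Z/m$. We recall the Borel construction from \cite{Seidel,SZ}. Perturb $\phi$ so that $\phi^m$ is nondegenerate. Choose an invariant Morse--Smale pair on $EG$, with finitely many critical points of each index, and a generic equivariant family of almost complex structures parametrized by $EG$. The complex is generated by the orientation lines of pairs $(z,x)$, where $z\in EG$ is a critical point and $x\in\Fix\phi^m$. Its differential counts Floer cylinders coupled to gradient lines in $EG$. In each degree it is a free $\Z[G]$-module of finite rank. The construction is written in \cite{SZ} for groups of prime order and reduced modulo that prime, but neither restriction is used to define this complex.

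Let $V$ be a $G$-module, and let $I$ be an interval whose ends are not critical values. Take the subquotient with action in $I$, tensor it with $V$, and take $G$-invariants. We denote the cohomology by
\[
\HF^*_{m,h}(\phi;V)^I,
\]
and we omit $I$ if $I=\R$. The usual properties hold. There are long exact sequences in $I$ and in $V$, and continuation maps show independence of the auxiliary choices. Shapiro's lemma holds. If the index of a subgroup of $G$ is invertible in $V$, then $G$-equivariant cohomology is the invariant part of the cohomology for that subgroup. The same construction applies to $m$-periodic orbits of a $1$-periodic Hamiltonian, with $\rho$ the shift of time by $1$.

\begin{prop}\label{prop:localization}
Let $m=pl$, where $p$ is an odd prime not dividing $l$, and let $h\mid l$. For every $I$ as above and every $j\gg0$,
\[
\dim\HF^j_{m,h}(\phi;\F_p)^I=\dim\HF^*_{l,h}(\phi;\F_p)^I .
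\]
\end{prop}
\begin{proof}
Let $P\subseteq G$ be the subgroup of order $p$. Moving the ends of $I$ slightly, we can apply \cite[Theorem 1]{SZ} to $\phi^l$. It states that the map $x\mapsto x^{\otimes p}$, followed by the equivariant pair-of-pants product, induces an isomorphism
\[
\HF^*(\phi^l;\F_p)^I\otimes\widehat H^*(P;\F_p)\longrightarrow\widehat{\HF}{}^*_P(\phi^m;\F_p)^I .
\]
The target is the $2$-periodic Tate version, which agrees with the Borel version in large degrees.

The map $\phi$ commutes with $\phi^l$ and preserves the action, so it acts on both sides. The isomorphism is equivariant. Indeed, $\phi$ carries the data defining the product to another admissible choice of data, and it intertwines the two products tautologically. Moreover, a path between two choices of data gives, through parametrized moduli spaces, a chain homotopy identifying the two products under the continuation isomorphisms.

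On the loop spaces, $\phi$ is joined to $\rho$ by the maps $\gamma\mapsto\phi\circ\gamma(\cdot+s)$, $s\in[0,1]$, which commute with $P$. So $\phi$ and $\rho$ induce the same maps on cohomology. Since $|G/P|=l/h$ is prime to $p$, the claim follows by taking the invariants of $\rho^h$.
\end{proof}

\section{Floer cylinders of small energy}\label{sec:local}

A \emph{periodic piece} is a compact set $B$, open in $\Fix\phi^m$ and of constant action $\mathcal A(B)$, with the following property. On a compact invariant neighborhood $U$ of $B$ we have $\phi=\delta\circ\psi_1^K$, where $\delta$ generates a free symplectic action of $\Z/N$, $N\mid m$, and $K$ is a $\delta$-invariant function vanishing to infinite order on $B$. The sets $B_i$ of Proposition \ref{prop:model} are periodic pieces.

On each such $U$, replace $K$ by a $\delta$-invariant Morse function $K'$ equal to $K$ near $\partial U$. This defines a Hamiltonian perturbation $\phi'$ of $\phi$. The following lemma is an equivariant form of a classical argument \cite[\S7]{SalZeh}, cf.\ \cite[Appendix C]{McLean}.

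\begin{lema}\label{lem:local}
Assume that $\Fix\phi^m$ is a finite disjoint union of periodic pieces. Let the functions $K'$ be sufficiently $C^\infty$-close to $K$, and let $I$ be sufficiently short.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The fixed points of $(\phi')^m$ are the critical points $x$ of the functions $K'$. The action of $x$ is $\mathcal A(B)+K'(x)$, and its degree is $\operatorname{ind}(x)-\CZ(B)$.
\item For a suitable $\rho$-invariant almost complex structure, the Floer cylinders with action in $I$ are the gradient lines of the functions $K'$, and they are regular.
\item The group $\HF^*_{m,h}(\phi';V)^I$ is the Borel cohomology, with coefficients in $V$, of the corresponding subquotient of the Morse complex. Here $\rho$ acts as $\delta$.
\end{enumerate}
\end{lema}
\begin{proof}
Fix a $\delta$-invariant compatible almost complex structure $J$ on each $U$. As $\delta$ acts freely, an arbitrarily small invariant change of $J$ makes $K'$ Morse--Smale \cite[Theorem 8.1]{SalZeh}. Put $J_t=(\psi_t^{K'})^*J$ on $U$. Extend it to a $\rho$-invariant family on $\widehat M$ which is cylindrical at infinity and depends continuously on $K'$ and $J$. For a cylinder $u$ in $U$, the substitution $v=\psi_t^{K'}(u)$ turns the Floer equation into
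\begin{equation}\label{eq:Floer}
\partial_sv+J(\partial_tv-X_{K'})=0,\qquad v(s,t+m)=v(s,t),
\end{equation}
and it turns $\rho$ into the composition of $\delta$ with the shift of $t$ by $1$.

We will use the following form of the Wirtinger inequality. If an $m$-periodic loop has uniformly small velocity $\xi$, then it lies in a coordinate chart, where $\xi$ has mean zero. Hence
\begin{equation}\label{eq:Wirtinger}
\|\xi\|_{L^2}\leq C\|\nabla_t\xi\|_{L^2},
\end{equation}
where $\nabla$ is a Hermitian connection and $C$ is a uniform constant.

(a) As $K'\to K$, the fixed points of $(\phi')^m$ approach the pieces, where $X_K$ and $\nabla X_K$ vanish. So the velocity of an $m$-periodic orbit of $X_{K'}$ satisfies $|\nabla_t\xi|\leq o(1)|\xi|$, and it is zero by \eqref{eq:Wirtinger}. The formulas for the action and the degree are the usual ones for constant orbits.

(b) Let $K'\to K$, and consider Floer cylinders $u$ whose energy tends to zero. They stay in a compact set by the maximum principle. By the mean value inequality, $du\to0$ uniformly. Hence each loop $u(s,\cdot)$ is close to a fixed point of $\phi^m$. By connectedness, $u$ eventually lies in one set $U$, and its distance from $B$ tends to zero. Thus $dv$, $X_{K'}\circ v$ and $(\nabla X_{K'})\circ v$ tend to zero uniformly.

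Put $\xi=\partial_tv$. Differentiating \eqref{eq:Floer} gives $|\nabla_s\xi+J\nabla_t\xi|\leq o(1)|\xi|$. Since $\xi$ decays exponentially, we can integrate by parts over the cylinder. The curvature term is $O(|dv|^2|\xi|^2)$, so
\[
\|\nabla_s\xi\|^2+\|\nabla_t\xi\|^2\leq o(1)\|\xi\|^2 .
\]
By \eqref{eq:Wirtinger}, eventually $\xi=0$, that is, $v$ is a gradient line.

The linearization at $v$ has the form $\partial_s+J_0\partial_t+S(s)$ with $S$ small. On sections of mean zero in $t$ it is invertible. On sections independent of $t$ it is the linearized Morse operator, which is onto.

(c) The same splitting identifies the Floer orientation lines with the Morse ones, because the nonconstant Fourier modes carry a circle action without fixed vectors and so are canonically oriented. This identification is natural with respect to $\delta$. The shift of $t$ acts trivially, being part of a circle action. By (b), we can compute in the window $I$ with a family of almost complex structures which is constant over $EG$. The complex is then the tensor product of the Morse complexes of $EG$ and of $K'$.
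\end{proof}

\section{Contact invariance of equivariant Floer cohomology}\label{sec:contact}

In this section we prove the following result. Its non-equivariant version, and the idea of passing to Hamiltonian Floer cohomology in two more dimensions, are due to McLean \cite[Appendix B]{McLean}.

\begin{prop}\label{prop:contact}
Let $\phi_0,\phi_1$ be A'Campo models whose contact pairs are related by a coorientation preserving contactomorphism. For suitable radial coordinates, there is an isomorphism of graded groups $\HF^*_{m,h}(\phi_0;V)\cong\HF^*_{m,h}(\phi_1;V)$ for all $m$, $h$ and $V$.
\end{prop}

\subsection{A common mapping torus}

Let $(T_i,\alpha_i,\theta_i)$ be as in Section \ref{sec:books}, with the same $\kappa$, and let $\Phi$ be the given contactomorphism. Its restriction to the binding $L$ lifts to the symplectization of $L$. This lift gives a map $\Psi$ between the ends of $T_0$ and $T_1$ which preserves $\alpha$ and $\theta$, and which extends smoothly over $L$. The germ $\Psi^{-1}\Phi$ fixes $L$ pointwise. Its normal derivative is null-homotopic, because both framings of $L$ are the Seifert framing. By the neighborhood theorem for contact submanifolds \cite[\S2.5]{Geiges}, applied with a parameter, this germ is contact isotopic to the identity relative to $L$. Cutting off the contact Hamiltonian of the isotopy, we can assume that $\Phi=\Psi$ near $L$.

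So we have one contact manifold $T$ with two pairs $(\alpha_0,\theta_0)$ and $(\alpha_1,\theta_1)$, which agree outside a compact set. We use the same radial coordinate $r$ for both. The group $H_1(T)=\Z$ is generated by a meridian of $L$. Hence $\theta_0$ and $\theta_1$ are homotopic, and the two gradings agree.

\subsection{Fibered collars in the symplectization}

Let $W=(0,\infty)\times T$ be the symplectization, with Liouville form $\varrho\alpha_0$. Over the end of $T$, this form equals $S\,d\theta+R\beta$, where $S=\kappa\varrho$ and $R=r\varrho$.

For $c>0$, let $\Sigma_{i,c}\subseteq W$ be the graph of $c\alpha_i$. Define a symplectic vector field $Z_i$ by $\omega(Z_i,\cdot)=d\theta_i$. It preserves $\theta_i$, and over the end of $T$ it equals $\partial/\partial S$. It is positively transverse to every $\Sigma_{i,c}$, since $d\theta_i$ is positive on the Reeb field of $\alpha_i$. Its flow therefore gives a collar
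\begin{equation}\label{eq:collar}
(-\varepsilon,\varepsilon)\times T,\qquad\omega=dy\wedge d\theta_i+c\,d\alpha_i,
\end{equation}
of $\Sigma_{i,c}$. The number $\varepsilon$ is uniform for $c$ in a compact set. The map $(y,\theta_i)$ is a flat symplectic fibration of this collar over an annulus, and its monodromy is that of the $i$-th open book. An almost complex structure on the collar is \emph{split} if it is the sum of a vertical one and of the lift of the standard structure of the annulus.

\begin{lema}\label{lem:barrier}
Assume that near $\{y=y_0\}$ the almost complex structure is split and the Hamiltonian vector field is vertical. A Floer or continuation cylinder with both ends on one side of $\{y=y_0\}$ does not cross this hypersurface.
\end{lema}
\begin{proof}
Otherwise, after moving $y_0$ to a regular value, the part of the cylinder on the other side is a nonempty compact surface $C$ with boundary. Near $\partial C$ the map $y+\sqrt{-1}\,\theta_i$ is holomorphic. So $d\theta_i$ has a constant nonzero sign along the oriented boundary. As $d\theta_i$ is closed on all of $W$, this contradicts Stokes' theorem.
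\end{proof}

Fix $c_-<c_+$ so that all hypersurfaces used below lie between $\Sigma_{0,c_-}$ and $\Sigma_{0,c_+}$. Let $k(R)$ be a function as in Section \ref{sec:Floer}, vanishing for $R\leq R_0$, with $R_0$ large.

Choose a nondecreasing function $b(y)$, equal to $0$ for $y\leq-\varepsilon/2$ and to a large constant $b_\infty$ for $y\geq\varepsilon/2$. We require that $\{b'=1\}$ consists of two intervals, which we call \emph{lower} and \emph{upper}, and that $b'>1$ exactly between them. Define
\[
H_{i,c}=b(y)+k(R),
\]
where $b$ is extended by constants outside the collar \eqref{eq:collar}.

We consider loops of period $m$ and of degree $m$ with respect to $\theta_i$. The orbits of $H_{i,c}$ among them lie over the two intervals. The action of a lower orbit is bounded independently of $b_\infty$, and that of an upper orbit differs from $b_\infty$ by a bounded amount. So for large $b_\infty$, the window $(-\infty,b_\infty/2)$ contains exactly the lower orbits, for all $c$ in question.

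The average of $\theta_i(\gamma(t))-t$ is a $\rho$-invariant map from this loop space to $\R/\Z$. Its equivariant homotopy class does not depend on $i$. It defines an equivariant local system $\Z[z^{\pm1}]$. Let $\mathcal H^*_{i,c}$ be the $G$-equivariant Floer cohomology of $H_{i,c}$ in the above window, with coefficients in $V[z^{\pm1}]$.

These groups, and the continuation maps between them, are well defined. Indeed, we use almost complex structures which are split near $\Sigma_{0,c_\pm}$, and which for large $R$ are products with a cylindrical structure. Then Lemma \ref{lem:barrier} and the maximum principle for $R$ keep all cylinders in a compact set.

\begin{lema}\label{lem:fiber}
We have $\mathcal H^{*+1}_{i,c}\cong\HF^*_{m,h}(\phi_i;V)$.
\end{lema}
\begin{proof}
First replace $y$ by $y+q$, where $q$ is a small compactly supported function on $T$ which depends only on $R$ for $R\geq R_0$. The collar is again a flat fibration, $k$ is parallel, and the monodromy changes by a Hamiltonian perturbation. We choose $q$ so that $q+k$ has positive derivative for $R\geq R_0$, and generically elsewhere. Then the $m$-th iterate of the fiberwise return map is nondegenerate.

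Use a split almost complex structure. By Lemma \ref{lem:barrier}, all cylinders stay in the collar. So they project to Floer cylinders of $b$ in the annulus. In the rotating coordinate $\vartheta=\theta_i-t$, the Hamiltonian of the annulus becomes $b(y)-y$. The lower interval gives a periodic piece which is a local minimum. Perturb $b(y)-y$ there to a Morse function with one minimum and one saddle, joined by two gradient lines which together go once around the annulus. By Lemma \ref{lem:local}(b), the projection of each relevant cylinder is a constant or one of these two lines, and it is regular. The linearized operator is triangular with respect to the splitting. Hence a generic vertical almost complex structure makes the cylinders themselves regular.

Over each of the two critical points, the loops form a copy of $\mathcal L_m$, on which the shift of time acts as $\rho$. So each critical point contributes a complex with cohomology $\HF^*_{m,h}(\phi_i;V)[z^{\pm1}]$, shifted by its index. Over a parametrized gradient line, the equation is the equivariant continuation equation between two choices of almost complex structures on the fiber. Therefore the connecting homomorphism is $\Phi_1+z\Phi_2$, where $\Phi_1,\Phi_2$ are isomorphisms not involving $z$. Such a map is injective, and its cokernel is isomorphic to $\HF^*_{m,h}(\phi_i;V)$.
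\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
Choose constants with $c_1\alpha_0<c_2\alpha_1<c_3\alpha_0<c_4\alpha_1$, and take $\varepsilon$ so small that the four collars are disjoint. Monotone homotopies give maps
\[
\mathcal H^*_{1,c_4}\longrightarrow\mathcal H^*_{0,c_3}\longrightarrow\mathcal H^*_{1,c_2}\longrightarrow\mathcal H^*_{0,c_1}.
\]
The composition of two consecutive maps is induced by a monotone family $c\mapsto H_{i,c}$. Along this family $b_\infty/2$ is never a critical value, so the composition is an isomorphism, cf.\ \cite[\S4.5]{BPS}. Hence the middle map is an isomorphism. We conclude by Lemma \ref{lem:fiber}.
\end{proof}

\section{The torsion of the A'Campo model}\label{sec:torsion}

\subsection{The invariant $\tau$}

Fix a resolution $Y$ of $f$, and integers $h\mid l$. Let $p$ be an odd prime larger than $l$ and than all the multiplicities $N_i$ on $Y$, and put $m=pl$. Let $\phi$ be an A'Campo model for an $m$-separating resolution $Y'$ obtained from $Y$ by blowing up double intersections.

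Let $\zeta$ be a primitive $p$-th root of unity, and let $\rho$ act on $\Lambda=\Z_p[\zeta]$ as multiplication by $\zeta$. We have $\Lambda/(1-\zeta)=\F_p$. For a graded group $H^*$ whose components are finite $p$-groups, put $\mathcal P(H^*)=\sum_j\log_p|H^j|\cdot t^j$.

\begin{definition}
Whenever the groups involved are finite in each degree, put
\[
A^I=\mathcal P\big(\HF^*_{m,h}(\phi;\Lambda)^I\big),\qquad
B^I=\mathcal P\big(\HF^*_{l,h}(\phi;\F_p)^I\big),\qquad
D^I=A^I-\frac{t}{1-t^2}B^I .
\]
If $D^\R$ is a Laurent polynomial in $t$, we define $\tau_{p,l,h}=D^\R(-1)$.
\end{definition}

For components $E_i,E_j$ on $Y$, let $e_{ij}(k)$ be the number of solutions of $aN_i+bN_j=k$ in positive integers. The main result of this section is the following formula.

\begin{prop}\label{prop:tau}
For every choice of the radial coordinate, $\tau_{p,l,h}$ is defined, and
\[
\tau_{p,l,h}=\sum_{i<j}\gcd(h,N_i,N_j)\,\chi(E_{ij}^\circ)\big(e_{ij}(pl)-e_{ij}(l)\big)-(p-1)\,c_{l,h}.
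\]
The sum is taken on $Y$, and $c_{l,h}$ does not depend on $p$.
\end{prop}

\subsection{Elementary windows}

The modification $Y'\to Y$ is toroidal. Its boundary divisors $E_v$, possibly disconnected, are indexed by certain primitive vectors $v\in\Z_{>0}^J$ with $E_J^\circ\neq\emptyset$. They satisfy $N_v=\sum v_iN_i$ and $\nu_v=\sum v_i\nu_i$. The open part $E_v^\circ$ is a bundle over $E_J^\circ$ whose fiber is an algebraic torus with fundamental group $\Z^J/\Z v$. Up to sign, the monodromy of $\widetilde E_v^\circ$ along this fiber is
\begin{equation}\label{eq:cover}
\Z^J/\Z v\longrightarrow\Z/N_v,\qquad x\longmapsto\textstyle\sum x_iN_i .
\end{equation}
Every primitive $v$ with $N_v\leq m$ occurs. Otherwise $v$ would be a positive integral combination of at least two rays of a smooth cone of the subdivision, which gives $N_v>m$.

Call a periodic piece \emph{free} if its multiplicity $N$ is divisible by $p$. Otherwise $N\mid l$, and we call it \emph{fixed}. We perturb $\phi$ as in Lemma \ref{lem:local}, and we keep the letter $\phi$ for the perturbation. We choose each $K'$ with distinct values on distinct critical $\delta$-orbits. By adding to $K'$ a small function which is constant near the piece, we also make the ranges of action of different pieces disjoint.

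The critical values are now distributed among finitely many short \emph{elementary windows} of two kinds. A \emph{free} window contains exactly the generators of one free piece. A \emph{fixed} window contains exactly one critical $\delta$-orbit of a fixed piece.

\begin{lema}\label{lem:free}
For a free window $I$, we have $B^I=0$, and $A^I$ is a Laurent polynomial. The sum of $D^I(-1)$ over all free windows is the first term in Proposition \ref{prop:tau}.
\end{lema}
\begin{proof}
A free piece contains no fixed points of $\phi^l$, so $B^I=0$. Consider the pieces corresponding to $v\in\Z^J_{>0}$ with $p\mid N_v\mid m$. By the choice of $p$, we have $|J|\geq2$.

The subgroup of $G$ acting trivially on these pieces has order prime to $p$, and it acts trivially on $\Lambda$. The quotient group acts freely. Since $K<0$ outside the piece, the Morse complex computes the cohomology of $(U,\partial U)$. By Lefschetz duality, this is the compactly supported cohomology of the interior of the piece. So by Lemma \ref{lem:local}(c), up to an even shift, we have to compute $H_c^*(\widetilde E_v^\circ/G;\Lambda)$, where $\Lambda$ is now a local system.

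Put $g=\gcd(N_i:i\in J)$. By \eqref{eq:cover}, the fiber of $\widetilde E_v^\circ/G\to E_J^\circ$ consists of $\gcd(h,g)$ tori of dimension $|J|-1$. Since $p\nmid gh$, the local system is nontrivial on each of them. In suitable coordinates on such a torus, it is pulled back from the first factor. The group $H_c^*(\C^*;\Lambda)$ is $\F_p$, placed in degree $2$. Hence the cohomology of the torus is finite. The value of its series $\mathcal P$ at $-1$ is $1$ if $|J|=2$, and $0$ if $|J|>2$.

By the Leray spectral sequence, the cohomology of $\widetilde E_v^\circ/G$ is finite too. Its contribution is $\gcd(h,g)\chi(E_J^\circ)$ if $|J|=2$, and $0$ otherwise.

Finally, let $J=\{i,j\}$. The map $v\mapsto(k/N_v)v$ identifies the primitive vectors satisfying $N_v\mid k$ with the solutions counted by $e_{ij}(k)$. So exactly $e_{ij}(m)-e_{ij}(l)$ of them satisfy $p\mid N_v\mid m$.
\end{proof}

\begin{lema}\label{lem:fixed}
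For a fixed window $I$, the series $A^I$ and $tB^I$ are supported in degrees of one and the same parity, and $D^I$ is a Laurent polynomial. The sum of $D^I(-1)$ over all fixed windows is $-(p-1)c_{l,h}$, where
\[
c_{l,h}=\sum_{N_v\mid l}\gcd(h,N_v)\,\chi(E_v^\circ)\,l\Big(\frac{\nu_v}{N_v}-1\Big)
\]
does not depend on $p$.
\end{lema}
\begin{proof}
Let $I$ contain the $\delta$-orbit of a critical point $x$ near a piece corresponding to $v$. This orbit splits into $e=\gcd(h,N_v)$ orbits of $G$, and their stabilizers contain the subgroup of order $p$. The cohomology of such a stabilizer with coefficients in $\Lambda$ is $\F_p$ in each positive odd degree, and zero otherwise.

Put $s=l(\nu_v/N_v-1)\in\Z$. By Proposition \ref{prop:model}(d) and Lemma \ref{lem:local}, the degree of $x$ is $\operatorname{ind}(x)-2ps$ for $\phi^m$, and $\operatorname{ind}(x)-2s$ for $\phi^l$. Therefore
\[
A^I=\frac{e\,t^{\operatorname{ind}(x)-2ps+1}}{1-t^2},\qquad
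B^I=e\,t^{\operatorname{ind}(x)-2s},\qquad
D^I(-1)=-(-1)^{\operatorname{ind}(x)}e\,(p-1)s .
\]
For the proper transform we have $s=0$. For the other $v$, the sum of $(-1)^{\operatorname{ind}(x)}$ over the $\delta$-orbits is $\chi(E_v^\circ)$. The vectors $v$ with $N_v\mid l$ and the varieties $E_v^\circ$ do not depend on $Y'$, so $c_{l,h}$ does not depend on $p$.
\end{proof}

\subsection{Additivity}

The series $A^I$ are infinite, so additivity at $t=-1$ does not follow from exactness alone. This is where localization enters.

\begin{lema}\label{lem:tail}
Let $I$ be an interval whose ends lie outside the elementary windows. Then $D^I$ is defined, and $(1+t)D^I$ is a Laurent polynomial.
\end{lema}
\begin{proof}
Write $H^j(V)=\HF^j_{m,h}(\phi;V)^I$. Each $H^j(\Lambda)$ is finite by Lemmas \ref{lem:free} and \ref{lem:fixed} and the long exact sequences.

View $\Lambda$ as the augmentation ideal in $0\to\Lambda\to\Z_p[\Z/p]\to\Z_p\to0$. The middle term is induced from a subgroup of $G$ of order prime to $p$, so its cohomology vanishes in large degrees. Hence $H^j(\Lambda)\cong H^{j-1}(\Z_p)$ for $j\gg0$. Multiplication by the generator of $\Z/p$ is an endomorphism of this short exact sequence. It equals $\zeta$ on $\Lambda$ and the identity on $\Z_p$. So $1-\zeta$ annihilates $H^j(\Lambda)$ for $j\gg0$.

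Let $a_j=\log_p|H^j(\Lambda)|$. The sequence $0\to\Lambda\xrightarrow{1-\zeta}\Lambda\to\F_p\to0$ and Proposition \ref{prop:localization} now give
\[
a_j+a_{j+1}=\dim H^j(\F_p)=B^I(1)\qquad\text{for }j\gg0 .
\]
Thus in large degrees all coefficients of $(1+t)A^I$ equal $B^I(1)$. The same holds for $tB^I/(1-t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tau}]
We add the elementary windows one at a time, in order of decreasing action. Let $I'$ be obtained from $I$ by adding the window $I_0$. Assume by induction that $D^I$ is a Laurent polynomial.

Let $Q_A$ and $Q_B$ be the series $\mathcal P$ of the images of the connecting homomorphisms from $I_0$ to $I$ in the two theories, graded by the degree of the source. Exactness gives
\begin{equation}\label{eq:additive}
D^{I'}=D^I+D^{I_0}-(1+t)Q,\qquad\text{where}\quad Q=Q_A-\frac{t}{1-t^2}Q_B .
\end{equation}
We claim that $Q=\sum q_jt^j$ is a Laurent polynomial. If $I_0$ is free, this follows from Lemma \ref{lem:free}. If $I_0$ is fixed, then $Q$ is supported in degrees of one parity, by Lemma \ref{lem:fixed}. For $j$ of that parity, the coefficient of $t^{j+1}$ in $(1+t)^2Q$ is $2q_j$. By \eqref{eq:additive} and Lemma \ref{lem:tail}, $(1+t)^2Q$ is a Laurent polynomial. So $q_j=0$ for $j\gg0$, which proves the claim.

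Hence $D^{I'}$ is a Laurent polynomial, and $D^{I'}(-1)=D^I(-1)+D^{I_0}(-1)$. We conclude by Lemmas \ref{lem:free} and \ref{lem:fixed}.
\end{proof}

\section{The Hodge filtration and double intersections}\label{sec:Hodge}

We keep the resolution $Y$. Formulas of the following type are known for the determinant of the cohomology of cyclic coverings, see \cite{MR,Fresan}. We include the proof of the version we need.

\begin{prop}\label{prop:Hodge}
Let $\lambda=\exp(-2\pi i\beta)$ with $\beta\in\Q\setminus\Z$. Up to a sign which depends only on $n$,
\[
\sum_q\Big(q-\frac{n-1}2\Big)\dim\Gr_F^qH_\lambda=\pm\sum_{i:\,N_i\beta\in\Z}\ \sum_{j\neq i}\chi(E_{ij}^\circ)\,\saw{N_j\beta}.
\]
\end{prop}
\begin{proof}
By a theorem of Denef and Loeser \cite[\S3.5]{DL}, the cohomology of the Milnor fiber has the same class, in the Grothendieck group of Hodge structures with a finite order automorphism, as
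\begin{equation}\label{eq:DL}
\sum_{J\not\subseteq\{0\}}(1-\mathbb L)^{|J|-1}\,[H_c^*(\widetilde E_J^\circ)],\qquad\mathbb L=[\Q(-1)].
\end{equation}
For a class in this group, let $\chi^q$ be the virtual dimension of $\Gr_F^q$ of its $\lambda$-part. We compute the \emph{moment} $\sum_q q\chi^q$ term by term. The terms with $|J|\geq3$ have moment zero. The term $J=\{i,j\}$ has moment $-\chi(E_{ij}^\circ)$ if both $N_i\beta$ and $N_j\beta$ are integers, and zero otherwise.

The term $J=\{i\}$ vanishes unless $N_i\beta\in\Z$. In that case $E=E_i$ is projective, of dimension $d=n-1$. Put $D_j=E\cap E_j$ and $D=\sum_{j\ne i}D_j$. The $\lambda$-part is the compactly supported cohomology of a unitary local system of rank one on $E\setminus D$. Let $\mathcal N$ be its logarithmic extension with residues $r_j\in(0,1]$. Then $r_j\equiv\pm N_j\beta$ modulo $\Z$, with a universal sign, and by \cite{Timmerscheidt}
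\[
c_1(\mathcal N)=-\sum_jr_jD_j,\qquad\chi^q=(-1)^q\chi\big(\Omega_E^q(\log D)\otimes\mathcal N\big).
\]
Let $x_a$ be the Chern roots of $T_E(-\log D)$, and $c_k$ its Chern classes. The Todd class of $E$ is that of $T_E(-\log D)$ multiplied by $1+\frac12D+\cdots$. Moreover,
\[
\frac{d}{dy}\Big|_{y=1}\prod_a\frac{x_a(1-ye^{-x_a})}{1-e^{-x_a}}
=-\sum_a\frac{x_a}{e^{x_a}-1}\prod_{b\neq a}x_b=-c_{d-1}+\frac d2c_d .
\]
We have $\int c_d=\chi(E_i^\circ)$ and $\int c_{d-1}D_j=\chi(E_{ij}^\circ)$. So by Hirzebruch--Riemann--Roch, the moment of this term is
\[
\frac d2\chi(E_i^\circ)+\sum_{j\neq i}\Big(r_j-\frac12\Big)\chi(E_{ij}^\circ).
\]
If $N_j\beta\notin\Z$, then $r_j-\frac12=\pm\saw{N_j\beta}$. If $N_j\beta\in\Z$, then $r_j-\frac12=\frac12$. In this case the contributions of $E_i$ and $E_j$ together cancel the moment of the term $\{i,j\}$.

By \eqref{eq:DL}, the sum of $\chi(E_i^\circ)$ over the $i$ with $N_i\beta\in\Z$ equals $(-1)^d\dim H_\lambda$. The formula follows.
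\end{proof}

For $g\geq1$, define a finitely supported function $w_g\colon\Q/\Z\to\Z$ by
\[
w_g(x)=\sum\chi(E_{ij}^\circ),
\]
where the sum runs over the ordered pairs $i\ne j$ with $\gcd(N_i,N_j)=g$ and $N_j/N_i\equiv x$ modulo $\Z$.

\begin{cor}\label{cor:odd}
The number $\sigma_\lambda(f)$ is determined by $n$, by $\dim H_\lambda$, and by the odd parts of the functions $w_g$.
\end{cor}
\begin{proof}
For $\lambda=1$, the symmetry of the spectrum gives $\sigma_1(f)=\frac n2\dim H_1$. Otherwise take $\beta\in(0,1)$. The spectral number attached to $\Gr_F^qH_\lambda$ is $n-1-q+\beta$. So it is enough to determine the right-hand side of Proposition \ref{prop:Hodge}.

For a pair counted by $w_g(x)$, the number $N_i$ is $g$ times the denominator of $x$, so it is the same for $x$ and $-x$. If $N_i\beta\in\Z$, then $\saw{N_j\beta}=\saw{N_i\beta\cdot x}$, which is odd in $x$.
\end{proof}

\section{Proof of Theorems \ref{theo:surfaces} and \ref{theo:sums}}\label{sec:proof}

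We start with a form of Chowla's theorem on the linear independence of cotangent values \cite{Chowla}.

\begin{lema}\label{lem:Chowla}
Let $w\colon\Q/\Z\to\Q$ have finite support. If $\sum_xw(x)\saw{kx}=0$ for all integers $k\geq1$, then $w$ is even.
\end{lema}
\begin{proof}
We can assume that $w$ is odd. Suppose that $w\neq0$, and let $N$ be the largest denominator in its support. We have the finite Fourier expansion
\[
\saw{ka/N}=\frac{\sqrt{-1}}{2N}\sum_{b=1}^{N-1}\cot\Big(\frac{\pi b}N\Big)\exp\Big(\frac{2\pi\sqrt{-1}\,kab}N\Big).
\]
As functions of $k$, the terms with smaller denominators involve no frequency of denominator $N$. Hence
\[
\sum_{a\in(\Z/N)^*}w(a/N)\cot(\pi ba^{-1}/N)=0\qquad\text{for all }b\in(\Z/N)^*.
\]
This is a convolution on $(\Z/N)^*$. For every odd Dirichlet character $\psi$ modulo $N$, the partial fraction expansion of the cotangent gives $\sum_b\psi(b)\cot(\pi b/N)=\frac{2N}\pi L(1,\psi)$, which is nonzero. So the odd function $a\mapsto w(a/N)$ on $(\Z/N)^*$ vanishes, a contradiction.
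\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sums}]
Call the two germs $f_0$ and $f_1$. If the contactomorphism reverses the coorientation, we compose it with complex conjugation. This replaces $f_1$ by the germ with conjugate coefficients, which has the same spectrum. So we can assume that the coorientation is preserved.

Fix a resolution of each germ. For a quantity attached to these resolutions, let $\Delta$ denote the difference of its two values. The Milnor fiber is homotopy equivalent to the infinite cyclic covering of the complement of the link, so $\Delta\dim H_\lambda=0$. By Corollary \ref{cor:odd}, it remains to prove that each $\Delta w_g$ is even.

Put $R_g(k)=\sum\chi(E_{ij}^\circ)\,e_{ij}(gk)$, where the sum runs over $i<j$ with $\gcd(N_i,N_j)=g$. Fix $l$. By Lemma \ref{lem:pair} and Proposition \ref{prop:contact}, we have $\Delta\tau_{p,l,h}=0$ for all $h\mid l$ and all large primes $p$. By Proposition \ref{prop:tau}, for each $h\mid l$ the sum
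\[
\sum_{g\mid l}\gcd(h,g)\,\Delta R_g(pl/g)
\]
is therefore an affine function of the large prime $p$. We have $\gcd(h,g)=\sum_{d\mid h,\,d\mid g}\varphi(d)$, where $\varphi$ is Euler's function. So the matrix $(\gcd(h,g))_{h,g\mid l}$ is a product of invertible triangular matrices. Taking $l=gk$, we find that $\Delta R_g(pk)$ is affine in $p$, for all $g$ and $k$.

Write $(N_i,N_j)=(ga,gb)$ with $a,b$ coprime. Let $\bar b$ be the inverse of $b$ modulo $a$, and $\bar a$ the inverse of $a$ modulo $b$. Popoviciu's formula \cite[Chapter 1]{BR}, stated for positive solutions, reads
\[
e_{ij}(gk)=\frac k{ab}-\saw{k\bar b/a}-\saw{k\bar a/b}-\tfrac12[a\mid k]-\tfrac12[b\mid k],
\]
where each bracket is $1$ if the divisibility holds and $0$ otherwise. The brackets do not change when $k$ is multiplied by a large prime.

Let $x\mapsto\bar x$ be the involution of $\Q/\Z$ which sends a reduced fraction $b/a$ to $\bar b/a$, and put
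\[
O_g(k)=\sum_x\Delta w_g(x)\,\saw{k\bar x}.
\]
We have shown that $O_g(pk)$ is affine in $p$. It is bounded, hence constant. The function $O_g$ is odd and periodic. By Dirichlet's theorem, there are arbitrarily large primes congruent to $1$, and to $-1$, modulo its period. Hence $O_g(k)=O_g(-k)$, so $O_g(k)=0$.

By Lemma \ref{lem:Chowla}, the function $x\mapsto\Delta w_g(\bar x)$ is even. The involution commutes with $x\mapsto-x$, so $\Delta w_g$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:surfaces}]
As before, we can assume that the contactomorphism preserves the coorientation, and hence the orientations of the sphere and of the link. The variation map and the intersection pairing of the Milnor fiber are determined by the infinite cyclic covering of the exterior of the link. So $f$ and $g$ have isomorphic Seifert forms. By \cite{Nemethi}, their spectra agree modulo $2\Z$.

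Fix $\beta\in(0,1]$, and let $\mu_k$ be the multiplicity of $\beta+k$ in the spectrum. Only $\mu_0,\mu_1,\mu_2$ can be nonzero. The spectrum modulo $2\Z$ gives $\mu_1$ and $\mu_0+\mu_2$. Theorem \ref{theo:sums} gives $\beta(\mu_0+\mu_1+\mu_2)+\mu_1+2\mu_2$. These three numbers determine $\mu_0$, $\mu_1$ and $\mu_2$.
\end{proof}

The last argument uses only that both spectra lie in the same open interval of length $3$. The spectrum of a rational singularity lies in $(1,n-1)$ \cite{Saito}, so we also get the following.

\begin{cor}\label{cor:rational}
Two isolated rational hypersurface singularities in $\C^n$, $n\leq5$, with embedded contactomorphic links have the same spectrum.
\end{cor}

\begin{example}
Let $f$ be homogeneous of degree $N$ in three variables. One blowup resolves it. The only double intersection is a smooth plane curve, of Euler characteristic $N(3-N)$. Proposition \ref{prop:tau} gives $\tau_{p,1,1}=N(3-N)\lfloor p/N\rfloor$, whose odd periodic part is $N(N-3)\saw{p/N}$. On the other hand, for $0<k<N$, the spectral numbers $k/N$ and $2+k/N$ have multiplicities $\binom{k-1}2$ and $\binom{N-k-1}2$. Their difference is $N(N-3)\saw{k/N}$, in agreement with Proposition \ref{prop:Hodge}.
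\end{example}

\begin{remark}\label{rem:limit}
We leave Question \ref{q} open for $n\geq4$. For $n=4$, at most one number is missing for each eigenvalue, namely $\sum_qq^2\dim\Gr_F^qH_\lambda$. By \eqref{eq:DL}, it involves the triple intersections of the resolution. The proof of Lemma \ref{lem:free} shows that the tori lying over these strata contribute zero to $\tau_{p,l,h}$.
\end{remark}

\begin{thebibliography}{BPS03}

\bibitem[A'C75]{ACampo} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. \textbf{50} (1975), 233--248.

\bibitem[BR15]{BR} M. Beck and S. Robins, \emph{Computing the continuous discretely}, 2nd ed., Springer, 2015.

\bibitem[BPS03]{BPS} P. Biran, L. Polterovich and D. Salamon, \emph{Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. \textbf{119} (2003), 65--118.

\bibitem[Bud03]{Budur-spectrum} N. Budur, \emph{On Hodge spectrum and multiplier ideals}, Math. Ann. \textbf{327} (2003), 257--270.

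\bibitem[Bud12]{Budur} N. Budur, \emph{Singularity invariants related to Milnor fibers: survey}, Contemp. Math. \textbf{566} (2012), 161--187.

\bibitem[Cho70]{Chowla} S. Chowla, \emph{The nonexistence of nontrivial linear relations between the roots of a certain irreducible equation}, J. Number Theory \textbf{2} (1970), 120--123.

\bibitem[DL01]{DL} J. Denef and F. Loeser, \emph{Geometry on arc spaces of algebraic varieties}, European Congress of Mathematics (Barcelona, 2000), Vol. I, Birkh\"auser, 2001, 327--348.

\bibitem[EF25]{EF} D. Eriksson and G. Freixas i Montplet, \emph{The spectral genus of an isolated hypersurface singularity and its relation to the Milnor number and analytic torsion}, Doc. Math. (2025), doi:10.4171/DM/1013.

\bibitem[FP24]{FP} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. \textbf{200} (2024), 153--299.

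\bibitem[Fre17]{Fresan} J. Fres\'an, \emph{Periods of Hodge structures and special values of the gamma function}, Invent. Math. \textbf{208} (2017), 247--282.

\bibitem[Gei08]{Geiges} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Gir02]{Giroux} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem[Kle11]{Klein} A. Klein, \emph{Symplectic monodromy, quasi-homogeneous polynomials and spectral flow}, arXiv:1104.2095.

\bibitem[MR04]{MR} V. Maillot and D. R\"ossler, \emph{On the periods of motives with complex multiplication and a conjecture of Gross--Deligne}, Ann. of Math. \textbf{160} (2004), 727--754.

\bibitem[McL19]{McLean} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. \textbf{23} (2019), 957--1056.

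\bibitem[Mil68]{Milnor} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton University Press, 1968.

\bibitem[N\'em95]{Nemethi} A. N\'emethi, \emph{The real Seifert form and the spectral pairs of isolated hypersurface singularities}, Compositio Math. \textbf{98} (1995), 23--41.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five}, preprint, 2026, github.com/openai/math.

\bibitem[Sai93]{Saito} M. Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993), 51--74.

\bibitem[SZ92]{SalZeh} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[Sei15]{Seidel} P. Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. \textbf{25} (2015), 942--1007.

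\bibitem[SZ21]{SZ} E. Shelukhin and J. Zhao, \emph{The $\Z/p\Z$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. \textbf{19} (2021); arXiv:1905.03666.

\bibitem[Ste77]{Steenbrink} J. H. M. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 525--563.

\bibitem[vS20]{vanStraten} D. van Straten, \emph{The spectrum of hypersurface singularities}, arXiv:2003.00519.

\bibitem[Tim87]{Timmerscheidt} K. Timmerscheidt, \emph{Mixed Hodge theory for unitary local systems}, J. Reine Angew. Math. \textbf{379} (1987), 152--171.

\bibitem[Var80]{Varchenko} A. N. Varchenko, \emph{Contact structures and isolated singularities}, Moscow Univ. Math. Bull. \textbf{35} (1980), no. 2, 18--22.

\end{thebibliography}

\end{document}
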